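# Resolvent estimates in strips and control of eigenfunctions on surfaces of nonpositive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a compact, non-flat surface of nonpositive curvature, whose geodesic flow need not be Anosov. We prove a polynomial resolvent estimate in a strip for the damped wave equation, provided the damping meets every geodesic along which the curvature vanishes identically. This gives exponential energy decay with an arbitrarily small loss of derivatives. We also show that every semiclassical measure either is carried by these flat geodesics or has full support.

## 1. Introduction

### 1.1. Spectral gap and resolvent estimates

Let $M$ be a smooth, compact, connected Riemannian surface without boundary, with curvature
$$K\le 0,\qquad K\not\equiv0 .$$
Let $\varphi_s$ be the Hamiltonian flow of $p=|\xi|^2/2$. A geodesic is *singular* if $K$ vanishes all along it. The singular geodesics form a closed invariant set $\mathrm{Sing}\subset S^*M$, which is empty exactly when the flow is Anosov [Eb73a].

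For $a\in C^\infty(M)$ with $a\geq 0$, the damped wave equation and its stationary operator are
$$(\partial_s^2+2a\partial_s-\Delta)u=0,\qquad \mathcal P(\tau)=-\Delta-\tau^2-2i\tau a. \tag{1.1}$$
The Anosov case was settled by Dyatlov, Jin and Nonnenmacher, following [DJ18, Ji20] in constant curvature.

**Theorem 1** ([DJN22]). *On a compact connected Anosov surface, every semiclassical measure of eigenfunctions has full support, and every $a\not\equiv 0$ gives exponential energy decay with a loss of derivatives.*

The proof uses the fractal uncertainty principle of [BD18], and uniform hyperbolicity is needed to produce sets with holes at every scale. Later developments concern higher dimensions [Co25], nonlinear phases [CD26] and cusps [CLT26]; see the survey [No26].

When $\mathrm{Sing}\neq\emptyset$, the closest result we know is Rivière's entropy bound [Ri10], which allows measures with proper support. For (1.1), one has exponential decay when *all* geodesics meet $\{a>0\}$ [RT74], and logarithmic decay in general [Le96]. We show that only the singular geodesics need to be controlled.

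**Theorem 2.** *Assume that $a\not\equiv0$ and that every singular geodesic meets $\{a>0\}$. There exist $\gamma,\tau_0,A,C>0$ such that, for $|\operatorname{Re}\tau|\ge\tau_0$ and $-\gamma\le\operatorname{Im}\tau\le1$, the operator $\mathcal P(\tau)$ is invertible and*
$$\|\mathcal P(\tau)^{-1}\|_{L^2\to L^2}\le C|\tau|^{-1+A\max(0,-\operatorname{Im}\tau)}\log|\tau|. \tag{1.2}$$

*Remark.* The assumption is essentially necessary: (1.2) fails if a singular geodesic stays at positive distance from $\operatorname{supp}a$ (Section 4.3). Flat cylinders are allowed. For an analytic metric, $\mathrm{Sing}$ consists of finitely many closed geodesics, so damping on finitely many arbitrarily small discs suffices.

Our second result concerns sequences satisfying
$$\|u_h\|_{L^2}=1,\qquad \|(-h^2\Delta-1)u_h\|_{L^2}=o(h/|\log h|), \tag{1.3}$$
for instance eigenfunctions. Their semiclassical measures are the limits $\langle \operatorname{Op}_h(q)u_h,u_h\rangle\to\int q\,d\mu$. They are invariant probability measures on $S^*M$.

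**Theorem 3.** *For every nonempty open $O\subset S^*M$ and every $\alpha>0$, there exists $C$ such that all these measures satisfy*
$$\int|K|\,d\mu\le C\mu(O)+\alpha. \tag{1.4}$$
*Consequently, either $\mu(\mathrm{Sing})=1$ or $\operatorname{supp}\mu=S^*M$.*

We do not decide whether the first alternative occurs for exact eigenfunctions.

### 1.2. Applications

**Decay of the energy.** Let $E(s)=\|\nabla u(s)\|^2+\|\partial_su(s)\|^2$.

**Theorem 4.** *Under the assumptions of Theorem 2, for every $m>0$ there exist $C,c>0$ such that the solutions of (1.1) satisfy, for $s\geq0$,*
$$E(s)\le Ce^{-cs}\big(\|u(0)\|_{H^{1+m}}^2+\|\partial_su(0)\|_{H^m}^2\big).$$

**Observability.**

**Corollary 1.1.** *Let $\omega\subset M$ be a nonempty open set meeting every singular geodesic. For small $h$ and all $u\in H^2(M)$,*
$$\|u\|_{L^2}\le C\|u\|_{L^2(\omega)}+C\frac{|\log h|}{h}\|(-h^2\Delta-1)u\|_{L^2}.$$
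*In particular, normalized eigenfunctions have mass bounded below on $\omega$.*

**Method.** We follow the scheme used by Vacossin for planar obstacles [Va22b, Proposition 2.2 and Section 3]. A bound $h^\beta$ on a logarithmic power of an open quantum map gives a resolvent estimate in a strip by a Neumann series, and a contour deformation then gives decay.

In [Va22b] the power bound is imported from [Va22a] and requires uniform hyperbolicity. Here no such bound holds for the whole propagator. We therefore expand the propagator according to the number of passages through $\{K<0\}$ and estimate the terms with many passages. The relevant sets have holes at most scales only, and we prove an uncertainty principle adapted to this situation.

The expansion into words with two holes comes from [DJ18], and the selection of good scales is Pliss's argument [Pl72]. Appendix A.2 uses the iteration of [BD18] and a compactness argument in the spirit of [JM22].

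**Organization of the paper.** Section 2 states the crucial estimate and deduces Theorems 2 and 3. Section 3 proves the estimate, and Section 4 contains the applications. The appendix collects the semiclassical tools and the uncertainty principle.

## 2. Proof of Theorems 2 and 3

### 2.1. Bounds for open quantum maps

#### 2.1.1. Definitions

Set
$$P_h=-\tfrac12h^2\Delta,\qquad U=e^{-iP_h/h},\qquad \Pi=\psi\big(h^{-1/2}(P_h-\tfrac12)\big),$$
where $\psi\in C_c^\infty(\mathbb R;[0,1])$ equals $1$ near $0$. Let
$$\overline K=\int_0^1|K|\circ\varphi_s\,ds .$$
We fix the following data:

- a function $v\in C^\infty(T^*M;[0,1])$ with $\overline K>0$ on $S^*M\cap\operatorname{supp}v$;
- two disjoint balls $B_1,B_2\subset T^*M$ of radius $3r_0$, centered on $S^*M$, called the *holes*.

Let $q_1,\dots,q_N$ belong to a fixed bounded subset of $C_c^\infty(T^*M)$, with $|q_n|\le1$. Define $\mathcal U_k$ by
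$$\prod_{n=1}^{N}U\operatorname{Op}_h\big(q_n(1-v+\zeta v)\big)=\sum_{k=0}^N\zeta^k\,\mathcal U_k, \tag{2.1}$$
where later factors stand on the left. For $|\zeta|=1$, each factor has norm at most $1+Ch$ by the sharp Gårding inequality. Hence $\|\mathcal U_k\|\le2$ when $N=O(|\log h|)$.

#### 2.1.2. The crucial bound

**Proposition 2.1.** *There exists $L>0$, depending only on $v$, with the following property. For every $A$ there exists $\beta=\beta(A,v,B_1,B_2)>0$ such that, if $N\le A|\log h|$ and each $q_n$ vanishes on one of the two holes, then for small $h$*
$$\|\mathcal U_k\Pi\|\le h^\beta\qquad\text{for all }k\ge L|\log h| .$$

We prove this in Section 3. We first replace the holes by a weak damping. Let $b\in C_c^\infty(T^*M;[0,1])$ equal $1$ on $B_1$ and $0$ on $B_2$. For $q\in C_c^\infty(T^*M)$ with $|q|\le1$, and $N=\lceil A|\log h|\rceil$, write
$$\mathcal M(z,\zeta)=U\operatorname{Op}_h\big(q(1-b+zb)(1-v+\zeta v)\big),\qquad \mathcal M(z,\zeta)^N=\sum_k\zeta^k\mathcal M_k(z).$$

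**Proposition 2.2.** *There exist $c>0$ and $z_0\in(0,1)$, depending on $A,v,b$ but not on $q$, such that for small $h$*
$$\|\mathcal M_k(z)\Pi\|\le2|z|^{cN}\qquad\text{for }z_0\le|z|\le1,\quad k\ge L|\log h| .$$

*Proof.* Expand each factor into its parts $q(1-b)$ and $zqb$. Proposition 2.1 applies to every resulting word, so
$$\|\mathcal M_k(z)\Pi\|\le(1+|z|)^Nh^\beta.$$
This is at most $h^{\beta/2}$ on a small fixed circle $|z|=z_0$. On $|z|=1$ the norm is at most $2$. Hadamard's three circles theorem gives the result. ∎

### 2.2. Proof of Theorem 2

**Reduction to a quantum map.** Let $Q=P_h-iha$, and let $D(s)=e^{-isQ/h}$ be the associated contraction semigroup. By Egorov's theorem, $D(1)=U\operatorname{Op}_h(q_a)+O(h)$ microlocally near $S^*M$. Here
$$q_a=\exp\Big(-\int_0^1a\circ\varphi_s\,ds\Big)$$
near $S^*M$, and $q_a$ is cut off to a thin neighborhood of $S^*M$. The states $(U\operatorname{Op}_h(q_a))^n\Pi f$ stay microlocalized on $S^*M$ for $n\le N$ (Appendix A.1). A telescoping sum therefore gives
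$$D(N)\Pi=(U\operatorname{Op}_h(q_a))^N\Pi+O(Nh).$$

Every forward geodesic meets $\{a>0\}\cup\{K<0\}$, since otherwise it would accumulate on an undamped singular geodesic. By compactness, we can choose $v$, an integer $T$ and $c_0>0$ such that
$$\prod_{n=0}^{T-1}\big(q_a(1-v/2)\big)\circ\varphi_n\le1-2c_0 . \tag{2.2}$$
Choose the holes and $b$ so that $q_a<1$ on $\operatorname{supp}b$. For $z_1<1$ close to $1$, the symbol $q=q_a/(1-b+z_1b)$ satisfies $|q|\le1$. Moreover $\mathcal M(z_1,1)=U\operatorname{Op}_h(q_a)$.

For $|\zeta|=1/2$, (2.2) gives $\|\mathcal M(z_1,\zeta)^T\|\le1-c_0$. By Cauchy's formula,
$$\|\mathcal M_k(z_1)\|\le C2^k(1-c_0)^{N/T}.$$
Fix $A$ so large that this is at most $h$ for all $k<L|\log h|$, and then fix $z_1\ge z_0$. Proposition 2.2 bounds the remaining coefficients. Summing over $k$, we obtain $\beta_1\in(0,1/2)$ such that
$$\|D(N)\Pi\|\le h^{\beta_1}. \tag{2.3}$$

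**End of proof.** Let $E=\frac12+ihy$ with $-\gamma\le y\le1$, and suppose $(Q-E)u=f$. The continuous-time form of the finite Neumann series is
$$u=e^{iNE/h}D(N)u+\frac ih\int_0^Ne^{isE/h}D(s)f\,ds .$$
The spectral theorem gives
$$\|(1-\Pi)u\|\le Ch^{-1/2}\|f\|+Ch^{1/2}\|u\|.$$
If $\gamma A<\beta_1$, then (2.3) allows us to absorb the terms in $u$ on the right. We get
$$\|u\|\le C|\log h|\,h^{-1-A\max(0,-y)}\|f\|.$$

For $\tau=h^{-1}+iy$ we have $\frac12h^2\mathcal P(\tau)=Q-E+O(h^2)_{L^2\to L^2}$, and this error can be absorbed as well. Since $\mathcal P(\tau)$ is Fredholm of index zero, (1.2) follows for $\operatorname{Re}\tau>0$. Complex conjugation gives the case $\operatorname{Re}\tau<0$. ∎

### 2.3. Proof of Theorem 3

Take $q=1$ near $S^*M$, and choose $b$ with $S^*M\cap\operatorname{supp}b\subset O$. For the moment $v$ and $A$ are arbitrary. With $c,z_0$ from Proposition 2.2, consider
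$$G(w)=\mathcal M(e^{-w/c},e^w)^N\Pi,\qquad 0\le\operatorname{Re}w\le w_0:=c|\log z_0| .$$
On the line $\operatorname{Re}w=0$ we have $\|G(w)\|\le1+o(1)$.

On the line $\operatorname{Re}w=w_0$, each term with $k\ge L|\log h|$ has norm at most $2e^{w_0N}z_0^{cN}=2$. Each other term has norm at most $2e^{w_0L|\log h|}$. Thus $\|G(w)\|\le e^{2w_0L|\log h|}$ on this line. By the three lines theorem, for fixed $y\in(0,1)$,
$$\|G(y/N)\|\le(1+o(1))e^{2yL/A}. \tag{2.4}$$

At $w=y/N$, the symbol of each factor is
$$q\Big(1+\frac yN\Big(v-\frac bc\Big)+O(y^2/N^2)\Big).$$
By (1.3), $\Pi u_h=u_h+o(1)$, and $U^nu_h=e^{-in/(2h)}u_h+o(1)$ uniformly for $|n|\le N$. Expanding the product gives
$$e^{iN/(2h)}\langle G(y/N)u_h,u_h\rangle=1+y\int(v-b/c)\,d\mu+O(y^2)+o(1).$$
Compare this with (2.4), let $h\to0$, and then let $y\to0$. We find
$$\int v\,d\mu\le c^{-1}\mu(O)+2L/A .$$

Choose $v=1$ on $S^*M\cap\{\overline K\ge\alpha/2\}$, and then take $A$ large. Since $\int|K|\,d\mu=\int\overline K\,d\mu$, we obtain (1.4).

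If $\mu(O)=0$ for some $O$, then letting $\alpha\to0$ shows that $K$ vanishes on $\operatorname{supp}\mu$. This set is invariant, so it lies in $\mathrm{Sing}$. ∎

## 3. Proof of Proposition 2.1

### 3.1. Jacobi fields

On $S^*M$, the linearized flow is the sum of a shear in the time and energy directions and of the evolution of $(J,J')$ under $J''=|K|J$.

Suppose that $J>0$ and $0\le J'\le C_0J$ at time $s_0$, where $C_0$ is a large fixed constant. By the Riccati equation, these inequalities persist at later times. Using the second solution $J(s)\int_{s_0}^sJ^{-2}$, we find for $s\ge s_0$
$$C^{-1}\frac{J(s)}{J(s_0)}\le\|d\varphi_{s-s_0}(\varphi_{s_0}\rho)\|\le C(1+s-s_0)\frac{J(s)}{J(s_0)} . \tag{3.1}$$

Call an integer $n$ a *visit* if $\varphi_n\rho$ lies in a small fixed neighborhood of $\operatorname{supp}v$, on which $\overline K$ is bounded below. At a visit we have $J'(n+1)\ge \overline K(\varphi_n\rho)J(n)$. Hence $J(n+2)\ge e^{c_v}J(n+1)$ for some $c_v>0$. If there are $k$ visits in $[0,n]$, then
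$$J(n)\ge e^{c_v(k-2)}J(0). \tag{3.2}$$

We set $L=\max(12,4/c_v)$. We also fix $c_1\in(0,1)$ so that, for small $h$, the first and second derivatives of $\varphi_s$ near $S^*M$ are at most $h^{-1/100}$ when $|s|\le c_1|\log h|+2$.

The parameter $\varepsilon\in(0,10^{-3})$ will be chosen last. Put
$$\delta=\tfrac12-\varepsilon,\qquad w=h^{1/2-2\varepsilon},\qquad r=h^{1/2-3\varepsilon}.$$

### 3.2. Localization

By Appendix A.1, products such as (2.1) move localized states along *pseudo-orbits*. These are sequences with $d(\rho_{j+1},\varphi_1\rho_j)\le Ch^\delta$.

**Lemma 3.1.** *Let $\rho\in S^*M$ and $n\le|\log h|^2$, and assume $\|d\varphi_n(\rho)\|\le h^{-1/2+4\varepsilon}$. Every pseudo-orbit starting within $r$ of $\rho$ stays within $h^{\varepsilon/2}$ of the orbit of $\rho$ up to time $n$.*

*Proof.* Let $J(0)=1$ and $J'(0)=0$, so that $rJ(j)\le Ch^\varepsilon$ for $j\leq n$. In local charts the deviations satisfy
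$$e_{j+1}=d\varphi_1e_j+O(|e_j|^2+r).$$
By (3.1), the quantities $E_j=|e_j|/J(j)$ satisfy
$$E_j\le C(1+n)\Big(r+\sum_{i<j}\big(J(i)E_i^2+r\big)\Big).$$
Induction gives $E_j\le C'(1+n)^2r$. Indeed, under this bound the quadratic terms sum to $O(|\log h|^{10}h^\varepsilon r)$. ∎

Let $F$ be a product of a bounded number of coefficients of expansions (2.1), of total length $N'\le A|\log h|$. Assume that its total degree in $\zeta$ is at least $\frac L3|\log h|$, and that every symbol $q_n$ in it vanishes on a hole.

We call $\rho\in S^*M$ *dead* for $F$ if there is $n\le N'$ with $\|d\varphi_n(\rho)\|\le h^{-1/2+4\varepsilon}$ such that one of the following holds:

- (a) $n<N'$, and $\varphi_n\rho$ is within $2r_0$ of the center of the hole used at time $n$;
- (b) $n=N'$.

**Lemma 3.2.** *For bounded $g$, the state $F^*g$ is localized away from the $r$-neighborhood of the dead points.*

*Proof.* Expand $F$ into words in the symbols $q_nv$ and $q_n(1-v)$. There are polynomially many words in $h^{-1}$. Apply one of them to a state localized within $r$ of a dead point, and use Lemma 3.1.

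In case (a), the state enters the hole and becomes $O(h^\infty)$. In case (b), the result is $O(h^\infty)$ unless the orbit has at least $\frac L3|\log h|$ visits. By (3.1) and (3.2), that would force $\|d\varphi_{N'}\|\ge h^{-1}$, which is excluded.

A partition into polynomially many small balls and passage to adjoints complete the proof. ∎

### 3.3. Porosity at most scales

A set $X\subset\mathbb R$ is *$\nu$-porous at $x$ at scale $s$* if $[x-s,x+s]$ contains an open interval of length $\nu s$ disjoint from $X$.

We use one global fact: the geodesic flow of $M$ is topologically mixing [Eb73b, Ba82]. That is, for nonempty open $O,O'\subset S^*M$, one has $\varphi_s(O)\cap O'\ne\emptyset$ for all large $s$.

Fix $x_0\in M$ and parametrize $S^*_{x_0}M$ by the angle, $\theta\mapsto\rho(\theta)$. Let $J(s,\theta)$ be the Jacobi field along the corresponding geodesic $\gamma_\theta$ with $J(0)=0$ and $J'(0)=1$. For an integer $1\le t\le c_1|\log h|$, set
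$$X=\{\theta:\ \varphi_{t+1}\rho(\theta)\text{ is not dead for }F\}.$$

**Lemma 3.3.** *Given $A$ and $\eta'>0$, there is $\nu>0$, independent of $\varepsilon$, such that the following holds for small $h$. At every $\theta_0\in X$, the set $X$ is $\nu$-porous at scale $2^{-j}$ for all but $\eta'|\log h|$ of the integers $j$ with*
$$h^{-1/3}\le2^j\le h^{-1/2+5\varepsilon}J(t+1,\theta_0). \tag{3.3}$$

*Proof.* **Good scales.** Define $s_j$ by $J(s_j,\theta_0)=2^j$ for $j\geq0$. The point does not satisfy (b). By (3.1) and the bound on $J'/J$, every $j$ in (3.3) therefore satisfies
$$t+1<s_j\le t+1+N'-c\varepsilon|\log h| .$$

Call $j$ *good* if $s_j-s_i\le\Lambda(j-i)$ for all $0\le i<j$. Working downwards, cover the other indices by disjoint intervals $(i,j]$ on which this inequality fails. Their total length is at most $(t+1+N')/\Lambda$. We fix $\Lambda\ge1$ so that this is at most $\eta'|\log h|$. For a good $j$,
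$$J(s,\theta_0)\le2^{\,j+1-(s_j-s)/\Lambda},\qquad0\le s\le s_j. \tag{3.4}$$

**Distortion.** Differentiating the Jacobi equation in $\theta$ gives
$$\partial_s\partial_\theta\log J=-J^{-2}\int_0^s(\partial_\theta K)J^2\,ds'.$$
Since $|\partial_\theta K|\le CJ$ and $J$ increases with $s$,
$$|\partial_\theta\log J(s,\theta)|\le C\int_0^s(s-s')J(s',\theta)\,ds' .$$
As long as $J(\cdot,\theta)\le2J(\cdot,\theta_0)$ on $[0,s_j]$, the right side is at most $C_\Lambda2^j$ by (3.4). A continuity argument shows that, for small $\sigma=\sigma(\Lambda,r_0)$,
$$\tfrac12\le \frac{J(s,\theta)}{J(s,\theta_0)}\le2\qquad\text{for }0<s\le s_j,\quad\theta\in I:=[\theta_0-\sigma2^{-j},\theta_0+\sigma2^{-j}]. \tag{3.5}$$

**Reaching a hole.** We work in the universal cover. There, the distance from a geodesic to another geodesic is a convex function of time.

Let $\Gamma_\pm$ be the two geodesic lines bounding the sector $\{\theta\in I\}$. By (3.4) and (3.5),
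$$d(\gamma_{\theta_0}(s_j),\Gamma_\pm)\ge\sigma/4,\qquad d(\gamma_{\theta_0}(s_j-10\Lambda),\Gamma_\pm)\le\sigma/256 .$$
Let $\widetilde\gamma$ be a geodesic whose initial vector is within $\sigma'$ of $\dot\gamma_{\theta_0}(s_j)$, where $\sigma'=\sigma'(\sigma,\Lambda)$ is small. Its distance to each line $\Gamma_\pm$ is larger at time $0$ than at time $-10\Lambda$. By convexity these distances increase for positive times, so $\widetilde\gamma$ stays in the sector.

For $T\ge1$, the point $\widetilde\gamma(T)$ thus lies on $\gamma_\theta$ for some $\theta\in I$. The geodesics $\widetilde\gamma$ and $\gamma_\theta(s_j+\cdot)$ are $3\sigma$-close at time $0$. By the triangle inequality they are also $3\sigma$-close at time $T$, and by convexity they are so in between. Their tangent vectors at time $T$ are therefore $C\sigma$-close. We require $C\sigma\le r_0/2$.

By mixing and compactness, there is $T_0\geq1$ such that, for $T\ge T_0$, every $\sigma'$-ball contains a point sent by $\varphi_T$ within $r_0$ of the center of any prescribed hole. Choose $T\in[T_0,T_0+1]$ so that $n=s_j+T-t-1$ is an integer. Then $n<N'$ for small $h$. We obtain $\theta\in I$ such that $\varphi_{s_j+T}\rho(\theta)$ is within $3r_0/2$ of the center of the hole used at time $n$.

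On $I$, the derivative of $\theta\mapsto\varphi_{s_j+T}\rho(\theta)$ is at most $C_{T_0}2^j$. Hence a subinterval of $I$ of length $\nu2^{-j}$ is sent within $2r_0$ of that center. On this subinterval, (3.1), (3.3) and (3.5) give
$$\|d\varphi_n(\varphi_{t+1}\rho(\theta))\|\le C|\log h|\,h^{-1/2+5\varepsilon}\le h^{-1/2+4\varepsilon}.$$
Its points therefore satisfy (a), and it is disjoint from $X$. ∎

Reversing time gives the analogues of Lemmas 3.1–3.3 for adjoint products. The only difference is a shift by one step in the position of the symbols.

### 3.4. End of proof

**Choice of a block.** Cut the product (2.1) into blocks of length $t=\lfloor c_1|\log h|\rfloor$, the last one possibly shorter. There are at most $m_0=A/c_1+2$ blocks. Decompose $\mathcal U_k$ according to the degrees $k_1,k_2,\dots$ of the blocks. This produces $O(|\log h|^{m_0})$ terms, so it suffices to bound one of them by a positive power of $h$.

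Each $k_i$ is at most $t\le k/12$. The blocks having total degree at least $k/3$ on both sides therefore carry degree at least $k/6$. One of them has $k_i\ge k/(6m_0)$. Write the term as $F\mathcal WG$, where $\mathcal W$ is this block.

We must bound $\langle\mathcal Wf,g\rangle$, where $f=G\Pi f_0$, $g=F^*g_0$ and $\|f_0\|=\|g_0\|=1$. Both $f$ and $g$ have bounded norm. Lemma 3.2 applies to $g$, and its time reversal applies to $f$. Moreover, $f$ is localized within $CNh^\delta\ll w$ of $S^*M$.

Set $\kappa=c_vL/(7m_0)$, and let $\eta$ be the absolute constant of Proposition A.1. Apply Lemma 3.3 with $\eta'=\eta\kappa/2$, and fix $\varepsilon<\min(10^{-3},\eta\kappa/20)$.

**Boxes.** For $\rho\in S^*M$, use Fermi coordinates $(x_1,x_2)$ along its geodesic $\gamma$. Let $J^u,J^s$ be the Jacobi fields with
$$J^u(-1)=J^s(t+1)=0,\qquad (J^u)'(-1)=1,\qquad (J^s)'(t+1)=-1 .$$
Their Wronskian $W$ is comparable to both $J^u(t)$ and $J^s(0)$, and $W\le Ch^{-1/100}$.

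At each time $s\in[0,t]$, define transverse linear coordinates $(\theta,\theta')$ by
$$(x_2,\xi_2)=\theta\,(J^u,(J^u)')+\theta'\,(J^s,(J^s)').$$
They are conserved by the linearized flow. As linear forms they have bounded norm, because $J^u,J^s=O(W)$ on $[0,t]$.

Let $R_\rho$ be the box at time $0$ on which $|\theta|$, $|\theta'|$, $|x_1|$ and $|\xi_1-1|$ are at most $w$. A pseudo-orbit starting in $R_\rho$ stays within $h^{0.48}$ of the central orbit up to time $t$. At each step, its jump and the nonlinear error change these coordinates, apart from the linear shear in $x_1$, by $O(h^\delta)$. It thus ends in the box $R'_\rho$ at time $t$ defined by
$$|\theta|,\ |\theta'|,\ |x_1-t|,\ |\xi_1-1|\le Cw|\log h| .$$

On a ball of radius $h^{0.48}$, the fields $J^u,J^s$ vary by $O(h^{0.46})$. Boxes that meet, even after a logarithmic dilation, therefore have comparable shapes. A maximal separated family of centers gives a partition of unity $\sum\chi_\rho=1$ on the region where $f$ is localized, with $\chi_\rho\in S_\delta$ supported in $R_\rho$.

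Choose $\chi'_\rho\in S_\delta$ equal to $1$ near $R_\rho'$ and supported in its double. Since $\varphi_t$ is injective, these supports overlap at most $|\log h|^C$ times. Put $f_\rho=\operatorname{Op}_h(\chi_\rho)f$ and $g_\rho=\operatorname{Op}_h(\chi_\rho')^*g$. Then
$$\langle\mathcal Wf,g\rangle=\sum_\rho\langle\mathcal Wf_\rho,g_\rho\rangle+O(h^\infty),\qquad\sum_\rho\big(\|f_\rho\|^2+\|g_\rho\|^2\big)\le|\log h|^C. \tag{3.6}$$

If the central orbit has fewer than $k_i$ visits, expanding $\mathcal W$ into words gives $\mathcal Wf_\rho=O(h^\infty)$. By (3.2), we may therefore assume that
$$W\ge h^{-\kappa}. \tag{3.7}$$

**The linear model.** We use the usual quadratic approximation (compare [CR97]). In Fermi coordinates the metric is
$$\big(1-\tfrac12K(\gamma(x_1))x_2^2+O(x_2^3)\big)^2dx_1^2+dx_2^2.$$
Consider half-densities localized within $h^{0.48}$ of $\varphi_s\rho$. On these, $P_h$ agrees up to $O(h^{1.4})$ with
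$$P^0(s)=\tfrac12(hD_1)^2+\tfrac12(hD_2)^2+\tfrac12K(\gamma(s))x_2^2 .$$
Each symbol in the block may be replaced by its value on the central orbit, with error $O(h^{0.4})$.

Let $U^0$ be the unitary evolution generated by $P^0(s)$ from time $0$ to time $t$. It preserves the required localization by the exact Egorov theorem. Duhamel's formula, followed by Cauchy's formula in $\zeta$, gives
$$\mathcal Wf_\rho=c_\rho U^0f_\rho+O(h^{1/3})\|f_\rho\|+O(h^\infty),\qquad|c_\rho|\le1. \tag{3.8}$$

The quantizations $\widehat\theta,\widehat\theta'$ of the two linear forms are conserved by this evolution, and their commutator is $\pm ih/W$. Thus, for Borel sets $X,Y$,
$$\|\mathbf 1_X(\widehat\theta(t))\,U^0\,\mathbf 1_Y(\widehat\theta'(0))\|=\|\mathbf 1_X\mathcal F_{h/W}\mathbf 1_{\pm Y}\|, \tag{3.9}$$
where $\mathcal F_\hbar$ is the unitary semiclassical Fourier transform on $\mathbb R$.

**Use of the uncertainty principle.** Let $X$ be the set of Section 3.3 for the point $x_0=\gamma(-1)$, with the angle measured from $\gamma$, restricted to $|\theta|\le r$. On this interval $J(t+1,\theta)$ is comparable to $W$. The curve $\varphi_{t+1}\rho(\theta)$ agrees with the $\theta$-axis up to $O(h^{0.9})$.

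Consider a point of $\operatorname{supp}\chi'_\rho$ with coordinate $\theta_1$. It is within $Cw|\log h|\ll r$ of $\varphi_{t+1}\rho(\theta)$ whenever $|\theta-\theta_1|\le w/W$. If it lies outside the $r$-neighborhood of the dead points, all these $\theta$ belong to $X$. The margin $w/W$ in $\theta$ corresponds to a distance comparable to $w\gg h^\delta$ in phase space at time $t$. By Lemma 3.2,
$$g_\rho=\mathbf 1_X(\widehat\theta(t))g_\rho+O(h^\infty).$$

Reversing time, and using the point $\gamma(t+1)$ and the product $G^*$, we obtain a set $Y$ with
$$f_\rho=\mathbf 1_Y(\widehat\theta'(0))f_\rho+O(h^\infty).$$

Rescale $X$ and $Y$ by a power of $2$ comparable to $r^{-1}$. The Fourier parameter becomes comparable to $2^{-n}$, where
$$n=\log_2(Wr^2/h)+O(1)\ge\kappa\log_2(1/h)$$
by (3.7). The range (3.3) covers all but $8\varepsilon\log_2(1/h)+O(1)$ of these $n$ scales. By Lemma 3.3 and the choice of constants, both sets are $\nu$-porous at each of their points at all but $\eta n$ scales.

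Proposition A.1 therefore bounds (3.9) by $Ch^{\kappa\beta_0}$. Together with (3.6) and (3.8), this gives
$$|\langle\mathcal Wf,g\rangle|\le|\log h|^C\big(h^{\kappa\beta_0}+h^{1/3}\big),$$
which proves Proposition 2.1. ∎

## 4. Application to energy decay and observability

### 4.1. Proof of Theorem 4

On the energy space $(H^1/\mathbb C)\oplus L^2$, consider the generator
$$\mathcal A(u_0,u_1)=(u_1,\Delta u_0-2au_1).$$
It is maximal dissipative and has compact resolvent.

It has no eigenvalue on the imaginary axis. Indeed, for such an eigenvector the dissipation identity gives $au_1=0$. Then $u_1$ solves a Helmholtz equation and vanishes on an open set, so $u_1=0$. It follows that $u_0$ is constant.

With Theorem 2 and elliptic regularity, this shows that $(\mathcal A+i\tau)^{-1}$ is holomorphic and polynomially bounded in a strip $-\gamma_1\le\operatorname{Im}\tau\le1/2$. As in [Va22b, Section 3], for a large integer $k$,
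$$e^{s\mathcal A}(1-\mathcal A)^{-k}=-\frac1{2\pi}\int_{\operatorname{Im}\tau=1/2}e^{-is\tau}(1+i\tau)^{-k}(\mathcal A+i\tau)^{-1}\,d\tau .$$
Moving the contour to $\operatorname{Im}\tau=-\gamma_1$ bounds this operator by $Ce^{-\gamma_1s}$. This proves the theorem for $m\geq k$. Interpolation with $\|e^{s\mathcal A}\|\le1$ gives every $m>0$. ∎

### 4.2. Proof of Corollary 1.1

If the inequality failed, there would be a sequence satisfying (1.3) whose measure $\mu$ vanishes over $\omega$. By Theorem 3, $\operatorname{supp}\mu\subset\mathrm{Sing}$. This support is nonempty and invariant, so it contains a point over $\omega$. This is a contradiction. The finitely many low-frequency eigenspaces are handled by unique continuation. ∎

### 4.3. Necessity of the condition on singular geodesics

Suppose that a singular geodesic stays at positive distance from $\operatorname{supp}a$. Along it, $\|d\varphi_s\|\le C(1+s)$. Let $e$ be a normalized coherent state centered on this geodesic, and let $T=\lfloor|\log h|^2\rfloor$. By Lemma 3.1,
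$$a\,e^{-isP_h/h}e=O(h^\infty)\qquad\text{for }0\le s\le T.$$

For a nonzero $\chi\in C_c^\infty(0,1)$, put
$$u_E=\int\chi(s/T)e^{is(E-P_h)/h}e\,ds.$$
Plancherel's theorem in $E$ gives
$$\int\Big(\frac{T^2}{h^2}\|(P_h-E-iha)u_E\|^2+\frac{(E-\frac12)^2}{h}\|u_E\|^2\Big)dE\le C\int\|u_E\|^2dE.$$
Hence some $E=\frac12+O(h^{1/2})$ has $u_E\neq0$ and
$$\|(P_h-E-iha)u_E\|\le ChT^{-1}\|u_E\|.$$
At $\tau=\sqrt{2E}/h$ this gives $\|\mathcal P(\tau)^{-1}\|\ge c\tau^{-1}\log^2\tau$, so (1.2) fails.

## Appendix A. Tools of semiclassical and harmonic analysis

### A.1. Localized states

For $\delta<1/2$, let $S_\delta$ denote the symbols supported in a fixed compact set and satisfying $\partial^\alpha\chi=O(h^{-\delta|\alpha|})$. A family $f$ is *localized in* a set $E$ if $\operatorname{Op}_h(\chi)f=O(h^\infty)$ whenever $\chi\in S_\delta$ is supported away from $E$.

We use the following consequences of the calculus and of Egorov's theorem for bounded times; see [Zw12] and [DJN22, Appendix A]. Sets may be enlarged by $Ch^\delta$ in each statement.

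1. If $f$ is localized in $E$, then $\operatorname{Op}_h(q)f$ is localized in $E\cap\operatorname{supp}q$, and $U^{\pm1}f$ is localized in $\varphi_{\pm1}(E)$.
2. The state $\Pi f$ is localized in $S^*M$. This follows by dividing symbols by powers of $p-\frac12$.
3. If the symbols $\chi_i$ are bounded in $S_\delta$, and the $h^\delta$-neighborhoods of their supports overlap at most $m$ times, then $\sum\|\operatorname{Op}_h(\chi_i)f\|^2\le Cm\|f\|^2$ up to $O(h^\infty)$. We use this for polynomially many symbols and $m\leq|\log h|^C$.

In item 1, one may use at each step a new cutoff, obtained by smoothing an indicator function at scale $h^\delta$. The remainders are thus uniform, and the statement can be iterated $O(|\log h|^2)$ times.

### A.2. An uncertainty principle with exceptional scales

In Lemma 3.3, $\nu$ deteriorates as the proportion of exceptional scales decreases. We therefore need the permitted proportion to be independent of $\nu$.

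**Proposition A.1.** *There is an absolute constant $\eta>0$ such that for every $\nu>0$ there are $\beta_0,C>0$ with the following property. Let $X,Y\subset\mathbb R$ be Borel sets. Suppose that each is $\nu$-porous, at each of its points, at all but $\eta n$ of the scales $2^{-1},\dots,2^{-n}$. Then, for $2^{-n}\le\hbar\le2^{1-n}$,*
$$\|\mathbf 1_X\mathcal F_\hbar\mathbf 1_Y\|\le C2^{-\beta_0n}.$$

The input is Beurling's gap theorem [Ko88, VII.A.2]. Suppose that a finite complex measure vanishes on disjoint intervals $(a_i,b_i)$, with $0<a_1<b_1<a_2<\cdots$ and
$$\sum_i\Big(\frac{b_i-a_i}{a_i}\Big)^2=\infty.$$
If its Fourier transform vanishes on an interval, then the measure is zero.

Fix a real even $\phi\in C_c^\infty(-1,1)$ with $\|\phi\|_2=1$. Set
$$Vf(x,\xi)=\int f(y)\phi(y-x)e^{-iy\xi}dy,\qquad \mathcal N_\rho(f)^2=\int_{\mathbb R^2}\frac{|Vf(\rho')|^2}{(1+|\rho-\rho'|)^{3}}\,d\rho' .$$
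Then $\int\mathcal N_\rho(f)^2d\rho=C\|f\|^2$.

**Lemma A.2.** *Given $\nu,R,\alpha>0$, there is an integer $m$ with the following property. Let $f\in L^2$ and $\rho=(x,\xi)$. Assume that:*

- *the set $H$ contains an interval of length $\nu$ inside $[x-2,x+2]$;*
- *for some $\xi'$ with $|\xi'-\xi|\le R$, and every $i\le m$, $\operatorname{supp}\widehat f$ is $\nu$-porous at $\xi'$ at no fewer than $i/2$ of the scales $2,4,\dots,2^i$.*

*Then*
$$|Vf(\rho)|^2\le m\,\mathcal N_\rho(\mathbf 1_Hf)^2+\alpha\,\mathcal N_\rho(f)^2 .$$

*Proof.* Otherwise there are counterexamples $f_m,H_m$ for all $m$. After translation, modulation and normalization, we may assume $\rho=0$ and $\mathcal N_0(f_m)=1$.

By the inversion formula for $V$, $|\langle f,g\rangle|$ is bounded by $\mathcal N_0(f)$ times a Schwartz seminorm of $g$. A subsequence of $f_m$ therefore converges in $\mathcal S'$ to some $f$. We have $|Vf(0)|^2\ge\alpha$, so $f\ne0$. Also $\mathcal N_0(\mathbf 1_{H_m}f_m)\to0$, so $f$ vanishes on an interval.

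By a diagonal extraction, for infinitely many $i$, $\widehat f$ vanishes on an interval of length $\nu2^i$ inside $[-2^i-R,2^i+R]$.

Multiply $f$ by a Schwartz function whose Fourier transform has small support, and convolve the result with a bump function of small support. Taking both close enough to the identity, we obtain a nonzero Schwartz function. It still vanishes on an interval, and its spectral gaps have shrunk by at most $1$.

Infinitely many of these gaps contain disjoint intervals on one half-line whose length is at least $\nu/16$ times their distance to $0$. This contradicts Beurling's theorem. ∎

**Lemma A.3.** *Let $\nu>0$ and $0<\eta_1<1/100$. The following holds for all large $\ell$. Suppose that the closed sets $X,Y$ are $\nu$-porous, at each of their points, at all but $\eta_1\ell$ of the scales $2^{-1},\dots,2^{-\ell}$ and $2,\dots,2^\ell$ respectively. If $\operatorname{supp}\widehat f\subset Y$, then*
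$$\|\mathbf 1_Xf\|^2\le4\eta_1\|f\|^2.$$

*Proof.* Let $m$ be given by Lemma A.2 for $\nu/2$ and for constants $R,\alpha$ chosen below. For $1\le j\le\ell-m$, define three sets:

- $X_j$ consists of the points of $X$ at which $X$ is $\nu$-porous at scale $2^{-j}$.
- $H_j=\{x:\ \nu2^{-j}/4\le d(x,X)\le2^{-j}\}$. It contains the middle half of each corresponding gap.
- $Y_j$ consists of the points of $Y$ at which, for every $i\le m$, at least half of the scales $2^{j+1},\dots,2^{j+i}$ are porous.

The sets $H_j$ overlap at most $C_\nu$ times. Each point of $Y$ lies outside $Y_j$ for at most $2\eta_1\ell$ indices $j$. To see this, cover those indices greedily by disjoint intervals in which more than half of the scales are exceptional.

Rescale so that $2^{-j}$ is the unit of length. By Plancherel's theorem,
$$\|\mathbf 1_{X_j}f\|^2\le\frac1{2\pi}\int_{d(x,X_j)\le1}|Vf|^2\,dx\,d\xi .$$
On the region $d(\xi,Y_j)< R$, apply Lemma A.2. On its complement, use that the $\xi$-marginal of $|Vf|^2/2\pi$ is the convolution of $|\widehat f|^2$ with the probability density $|\widehat\phi|^2$. This gives
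$$\|\mathbf 1_{X_j}f\|^2\le Cm\|\mathbf 1_{H_j}f\|^2+\|\mathbf 1_{Y\setminus Y_j}\widehat f\|^2+\Big(C\alpha+\int_{|\xi|\geq R}|\widehat\phi|^2\Big)\|f\|^2 .$$

Choose $R$ and $\alpha$ so that the last bracket is at most $\eta_1$. Summing over $j$ yields
$$(\ell-m-\eta_1\ell)\|\mathbf 1_Xf\|^2\le(C_\nu m+3\eta_1\ell)\|f\|^2 .$$
The result follows for large $\ell$. ∎

*Proof of Proposition A.1.* Fix a Schwartz function $\phi_1\ge0$ with $\operatorname{supp}\widehat\phi_1\subset[-1,1]$ and $\int_{-1}^1\phi_1\ge1$. Let $C_1=\int\phi_1$. Fix $\eta_1<1/100$ so that
$$4C_1(3\sqrt{\eta_1})^{1/2}\le\tfrac12,$$
and set $\eta=\eta_1/20$. These constants are absolute. The integer $\ell$ will be large depending on $\nu$.

After a reflection if necessary, we must bound $\|\mathbf 1_Xf\|$ when $\widehat f$ is carried by $Y/\hbar$. At each of its points, this set is $\nu/2$-porous at all but $\eta n+1$ of the scales $2,\dots,2^n$.

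Group the indices into $B=\lfloor n/\ell\rfloor$ blocks $(i\ell,(i+1)\ell]$. Call a block *bad* at a point if it contains more than $\eta_1\ell/2$ exceptional scales. For large $n$, each point has at most $B/4$ bad blocks.

Partition $X$ and $Y/\hbar$ according to the set of bad blocks. This gives at most $4^B$ pairs $(X',Y')$. For each pair, at least $B/2$ blocks are good for both sets.

Fix such a pair, and let $d_i=2^{-(i+1)\ell}$. Define
$$\Psi_i=d_i^{-1}\phi_1(\cdot/d_i)*\mathbf 1_{X'+[-d_i,d_i]} .$$
Then $0\le\Psi_i\le C_1$ and $\Psi_i\ge1$ on $X'$. For an absolute constant $R_1$, we also have $\Psi_i\le\eta_1$ outside the $R_1d_i$-neighborhood of $X'$.

Let $\widehat f_0$ be carried by $Y'$, and set $f_{i+1}=\Psi_if_i$. The spectrum of $f_i$ lies within $2^{i\ell+1}$ of $Y'$.

Suppose that block $i$ is good for both sets. After rescaling by $2^{i\ell}$, the closures of these two neighborhoods satisfy the hypotheses of Lemma A.3 with $\nu/4$ in place of $\nu$. Indeed, thickening destroys only $O_\nu(1)$ further scales, which is less than $\eta_1\ell/2$ for large $\ell$. Therefore
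$$\|f_{i+1}\|\le3C_1\sqrt{\eta_1}\,\|f_i\|.$$
For every other block, $\|f_{i+1}\|\le C_1\|f_i\|$.

Since $\|\mathbf 1_{X'}f_0\|\le\|f_B\|$, summing over the pairs gives
$$\|\mathbf 1_X\mathcal F_\hbar\mathbf 1_Y\|\le(4C_1)^B(3\sqrt{\eta_1})^{B/2}\le2^{-B}.$$
This proves the proposition with $\beta_0=1/\ell$. ∎
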